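\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\LL}{{\mathbf L}}
\newcommand{\vx}{{\mathbf x}}
\newcommand{\vy}{{\mathbf y}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\wh}{\widehat}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Normed bilinear forms]{Normed bilinear forms: a superlinear lower bound
in Hurwitz's sums of squares problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p*q$ be the least $N$ for which $(x_1^2+\dots+x_p^2)(y_1^2+\dots+y_q^2)$ is a sum
of $N$ squares of real bilinear forms. The problem of estimating $p*q$ goes back to
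Hurwitz. Topological methods give $n*n\geq(2-o(1))n$, and it has been open whether $n*n$
grows faster than linearly. We show that it does. We prove that
$p*q\geq\frac12(pq)^{3/5}$ for all $p$ and $q$, and that $n*n\geq c\,n^{17/14}$ for an
absolute constant $c>0$. The second estimate also improves the bound $\Omega(n^{6/5})$
that Hrube\v{s}, Wigderson and Yehudayoff obtained for integer coefficients. We regard a
sums of squares formula as a linear measurement map that is isometric on matrices of rank
one, and we exploit a cancellation in the third tensor power of this map.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Problem Setup}

A \emph{sums of squares formula of size $(p,q,N)$} is an identity
\begin{equation}\label{eq:sos}
 (x_1^2+\dots+x_p^2)(y_1^2+\dots+y_q^2)=z_1^2+\dots+z_N^2
\end{equation}
in which every $z_k$ is bilinear in $\vx=(x_1,\dots,x_p)$ and $\vy=(y_1,\dots,y_q)$.
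Coefficients are real unless we say otherwise. Multiplication of real numbers, complex
numbers, quaternions and octonions gives formulas of size $(n,n,n)$ for $n=1,2,4,8$. In
1898 Hurwitz \cite{Hu98} proved that no other $n$ is possible, and he raised the question
of which sizes $(p,q,N)$ occur. The book \cite{Sh00} describes the history of this
question and its ties to algebra, geometry and topology.

\begin{defi}
A bilinear form $\LL:\R^p\times\R^q\to\R^N$ is \emph{normed} if
$|\LL(\vx,\vy)|=|\vx|\,|\vy|$ for all $\vx,\vy$. It is \emph{nonsingular} if
$\LL(\vx,\vy)\ne0$ whenever $\vx\neq0$ and $\vy\ne0$. We write $p*q$ for the least $N$
that admits a normed form, and $p\#q$ for the least $N$ that admits a nonsingular one.
\end{defi}

Thus \eqref{eq:sos} says that $\LL=(z_1,\dots,z_N)$ is normed. We have
$\max\{p,q\}\le p\#q\le p*q\le pq$, and multiplication of polynomials shows that
$p\#q\le p+q-1$. The bounds $n\le n*n\le n^2$ leave even the order of growth of $n*n$
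undecided. We study the following question, which is discussed in \cite{HWY11,HWY13}.

\medskip
\noindent{\bf Growth Question for Sums of Squares Formulas:}
\emph{Is $n*n=O(n)$, as is the case for $n\#n$? Or is there an $\varepsilon>0$ such that
$n*n\ge n^{1+\varepsilon}$ for all large $n$?}

\subsection{Related Results}

\subsubsection{Nonsingular Bilinear Forms and Matrix Recovery}
The classical lower bounds for $p*q$ are really bounds for $p\#q$. The first is the
parity condition on binomial coefficients due to Stiefel \cite{St41} and Hopf
\cite{Ho41}. Nonimmersion theorems for real projective spaces, such as those of James
\cite{Ja63} and Davis \cite{Da84}, give $n\#n\ge(2-o(1))n$. Since $n\#n\le 2n-1$, no
argument that uses only nonsingularity can reach $2n$.

In their work on generalized phase retrieval, Wang and Xu \cite{WX19} identify a bilinear
form with the linear measurement map $\vx\vy^T\mapsto\LL(\vx,\vy)$ on $p\times q$
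matrices. Nonsingularity becomes the condition that no matrix of rank one is annihilated.
This lifting, which in phase retrieval goes back to \cite{CSV13}, lets them prove that
$p+q-1$ generic matrices of prescribed ranks define a nonsingular form. It also gives
them an algebraic proof of the Stiefel--Hopf condition. They do not consider the growth
of $p*q$.

\subsubsection{Sums of Squares Formulas}
Hurwitz \cite{Hu23} and Radon \cite{Ra22} determined when $p*q=q$, and their construction
yields $n*n=O(n^2/\log n)$. Hrube\v{s} \cite{Hr24} found formulas with $O(n^{1.62})$
squares when complex coefficients are allowed. For certain small sizes, notably
$p=q=16$, Lam and Yiu \cite{LY89} used the geometry of normed forms to go beyond
$p\#q$. The best asymptotic lower bound for real coefficients that we know of is
still $(2-o(1))n$.

Hrube\v{s}, Wigderson and Yehudayoff \cite{HWY11} showed that a bound $n^{1+\varepsilon}$
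for complex coefficients would imply an exponential lower bound for noncommutative
circuits computing the permanent. For \emph{integer} coefficients they proved the bound
$\Omega(n^{6/5})$ \cite{HWY13}. Their argument is combinatorial. It depends on the fact
that in an integer formula each monomial $x_iy_j$ occurs in exactly one $z_k$, which
fails for real coefficients.

\subsection{Our Contribution}
We answer the Growth Question by proving
\[
 p*q\ \ge\ \tfrac12\,(pq)^{3/5}\qquad\text{and}\qquad n*n\ \ge\ c\,n^{17/14},
\]
where $c>0$ is an absolute constant. Since $17/14>6/5$, the second inequality is new for
integer coefficients as well. We do not determine the order of growth of $n*n$, and our
argument does not apply to complex coefficients.

Under a lifting also used in \cite{WX19}, a normed form becomes a
measurement map that is isometric on matrices of rank one. In Section 2 we encode this
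map by its Gram matrix $G$, which has rank at most $N$. In Section 3 we evaluate the
third tensor power of the map on matrices of rank one. The term of highest order cancels,
so these values cannot be large. In Section 4 we build from $G$ a family of rank one
matrices on which the values must be large if $N$ is small. Comparing the two estimates
gives the first inequality (Theorem \ref{th:main}). In Section 5 we use the cancellation
a second time to control the terms that survive, and obtain the second inequality
(Theorem \ref{th:square}).

The description of normed forms by Gram matrices is known; see Parker \cite{Pa83} and
Toth \cite{To87}. Partial transposition and realignment are standard tools in quantum
information theory. Our repeated use of the Cauchy--Schwarz inequality is in the spirit
of Gowers \cite{Go01}. Apart from basic matrix inequalities, the proofs are
self-contained.

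\section{Equivalent Formulations for Normed Bilinear Forms}

The indices $h,i,j,k,l,m$ range over $\{1,\dots,p\}$, and the indices $a,b,c,d,e,f$ range
over $\{1,\dots,q\}$. A sum without stated limits runs over all indices that are not
free. We write the entries of a matrix $M$ on $\R^p\otimes\R^q$ as $M[ia|jb]$. Its
\emph{partial transpose} and its \emph{partial traces} are given by
\[
 M^\Gamma[ia|jb]=M[ib|ja],
\]
\[
 (\tr_1M)[a|b]=\sum_iM[ia|ib],\qquad (\tr_2M)[i|j]=\sum_aM[ia|ja].
\]
Partial traces preserve the positive semidefinite order $\preceq$. The map $\Gamma$ is an
involution, it sends symmetric matrices to symmetric matrices, and
$\tr(M^\Gamma M')=\tr(MM'^\Gamma)$.

For a bilinear form $\LL$, let $L_{ia}\in\R^N$ be its value on the $i$th standard basis
vector of $\R^p$ and the $a$th standard basis vector of $\R^q$. Let $L_{ia}(z)$ be the
$z$th coordinate of this vector. The \emph{Gram matrix} of $\LL$ is
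\[
 G[ia|jb]=\inner{L_{ia},L_{jb}}.
\]

\begin{theo}\label{th:equiv}
Let $\LL:\R^p\times\R^q\to\R^N$ be bilinear, with Gram matrix $G$. The following are
equivalent:
\begin{itemize}
\item[\rm(1)] $\LL$ is normed.
\item[\rm(2)] The linear map $\R^{p\times q}\to\R^N$, $Q\mapsto\sum Q_{ia}L_{ia}$,
preserves the Frobenius norm of every matrix of rank one.
\item[\rm(3)] $G+G^\Gamma=2I$.
\end{itemize}
\end{theo}

\begin{proof}
(1) $\Leftrightarrow$ (2). The matrix $\vx\vy^T$ has norm $|\vx|\,|\vy|$, and its image is
$\LL(\vx,\vy)$.

(1) $\Leftrightarrow$ (3). We have $|\LL(\vx,\vy)|^2=\sum G[ia|jb]\,x_ix_jy_ay_b$. Two such
polynomials agree exactly when their coefficient arrays agree after symmetrization in
$i,j$ and in $a,b$. Because $G$ is symmetric, its symmetrization is $(G+G^\Gamma)/2$. The
polynomial $|\vx|^2|\vy|^2$ corresponds to $I$.
\end{proof}

From now on $\LL$ is normed, and we put
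\[
 D=pq,\qquad A=G-I,\qquad \lambda=\tr(G^2)/D.
\]
Our lower bounds for $N$ will come from upper bounds for $\lambda$.

\begin{lem}\label{le:basic}
\begin{itemize}
\item[\rm(1)] $A[ia|jb]=-A[ib|ja]=-A[ja|ib]$.
\item[\rm(2)] $\tr_1G=pI$, $\tr_2G=qI$, $\tr G=D$ and $\tr(A^2)=D(\lambda-1)$.
\item[\rm(3)] $1\le\lambda\le p$ and $N\ge D/\lambda$.
\end{itemize}
\end{lem}

\begin{proof}
Part (1) restates $A^\Gamma=-A$ and $A^T=A$. It shows that the partial traces of $A$
vanish, which gives (2) and $\lambda\ge1$. It also shows that $L_{j1},\dots,L_{jq}$ are
orthonormal for each $j$. By Bessel's inequality every row of $G$ has squared length at
most $p$, so $\lambda\le p$. Finally, $G$ has rank at most $N$, and hence
$D^2=(\tr G)^2\le N\tr(G^2)=ND\lambda$.
\end{proof}

\section{The Third Tensor Power of a Normed Bilinear Form}

\subsection{Terminology From Matrix Analysis}
For $1\le\alpha\le\infty$, let $\norm{M}_\alpha$ be the $\ell^\alpha$ norm of the singular
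values of $M$. Thus $\norm{M}_2$ is the Frobenius norm and $\norm{M}_\infty$ is the
operator norm. We use H\"older's inequality (see \cite[Chapter IV]{Bh97}) in the form
\begin{equation}\label{eq:holder}
 |\tr(M_1M_2M_3M_4)|\le\prod_{t=1}^4\norm{M_t}_{\alpha_t}
 \qquad\text{if }\ \sum_{t=1}^4\frac1{\alpha_t}=1 .
\end{equation}
For an array $u$ of real numbers or of vectors, $\norm{u}$ is the Euclidean norm of the
list of all its entries.

Let $P$ be a matrix on a tensor product of two Euclidean spaces. Its \emph{realignment}
$\wh P$ is the matrix
\[
 \wh P[rr'|ss']=P[rs|r's'] .
\]
It has the same entries as $P$, so $\norm{\wh P}_2=\norm{P}_2$. The next lemma is the
usual norm bound for completely positive maps.

\begin{lem}\label{le:realign}
If $P\succeq0$, then
$\norm{\wh P}_\infty^2\le\norm{\tr_1P}_\infty\norm{\tr_2P}_\infty$.
\end{lem}

\begin{proof}
Write $P[rs|r's']=\sum_tM_t[r,s]\,M_t[r',s']$. Then $\tr_2P=\sum_tM_tM_t^T$,
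$\tr_1P=\sum_tM_t^TM_t$, and $\wh P$ is the map $Z\mapsto\sum_tM_tZM_t^T$. For matrices
$Y$ and $Z$, the Cauchy--Schwarz inequality gives
\begin{align*}
 \Bigl|\sum_t\tr(Y^TM_tZM_t^T)\Bigr|^2
 &\le\sum_t\norm{Y^TM_t}_2^2\,\sum_t\norm{ZM_t^T}_2^2\\
 &\le\norm{\tr_2P}_\infty\norm{Y}_2^2\,\norm{\tr_1P}_\infty\norm{Z}_2^2 .\qedhere
\end{align*}
\end{proof}

\subsection{Cancellation on Matrices of Rank One}
We allow the two arguments of $\LL$ to be exchanged in each tensor factor. Accordingly we
write $L_{ai}=L_{ia}$ and $G[ai|bj]=G[ia|jb]$, and likewise for $A$.

\begin{defi}\label{de:pair}
Two real arrays $u[r_1r_2r_3;\xi]$ and $v[s_1s_2s_3;\zeta]$ form a \emph{matched pair} if,
for each $t$, one of $r_t,s_t$ ranges over $\{1,\dots,p\}$ and the other over
$\{1,\dots,q\}$. The indices $\xi$ and $\zeta$ range over arbitrary finite sets. Define an
array $H=H(u,v)$ of vectors in $(\R^N)^{\otimes3}$ by
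\[
 H[\xi,\zeta]=\sum u[r_1r_2r_3;\xi]\;v[s_1s_2s_3;\zeta]\;
 L_{r_1s_1}\otimes L_{r_2s_2}\otimes L_{r_3s_3}.
\]
For $S\subseteq\{1,2,3\}$, the \emph{marginal} $U_S$ is obtained by summing
$u[r_1r_2r_3;\xi]\,u[r_1'r_2'r_3';\xi]$ over $\xi$ and over $r_t=r_t'$ for all
$t\notin S$. It is a positive semidefinite matrix with rows $(r_t)_{t\in S}$ and columns
$(r'_t)_{t\in S}$. The marginal $V_S$ of $v$ is defined in the same way. We abbreviate
$U_{\{1,2\}}$ to $U_{12}$, and so on.
\end{defi}

Each $H[\xi,\zeta]$ is the value of the third tensor power of the measurement map on a
matrix of rank at most one. Both of our main theorems rest on the following identity.

\begin{theo}\label{th:cancel}
For every matched pair $u,v$ we have
\[
 \norm{H(u,v)}^2=\norm{u}^2\norm{v}^2+E_{12}+E_{13}+E_{23},
\]
where, for each two-element set $S$,
\begin{equation}\label{eq:E}
 |E_S|\le\norm{\wh U_S}_\alpha\,\norm{\wh V_S}_\beta\,\norm{\wh A}_\gamma^2
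 \qquad\text{whenever }\ \frac1\alpha+\frac1\beta+\frac2\gamma=1 .
\end{equation}
Moreover, if $S=\{t,t'\}$, then
\begin{equation}\label{eq:marg}
 \norm{\wh U_S}_\infty^2\le\norm{U_t}_\infty\norm{U_{t'}}_\infty,\qquad
 \norm{\wh V_S}_\infty^2\le\norm{V_t}_\infty\norm{V_{t'}}_\infty .
\end{equation}
\end{theo}

\begin{proof}
Expanding the square gives
\[
 \norm{H}^2=\sum U_{123}[r|r']\;V_{123}[s|s']\,\prod_{t=1}^3G[r_ts_t|r_t's_t'] .
\]
Substitute $G=I+A$ in each of the three factors. We obtain $\norm{H}^2=\sum_SE_S$, where
$S$ runs over the subsets of $\{1,2,3\}$ and
\[
 E_S=\sum U_S[r|r']\;V_S[s|s']\,\prod_{t\in S}A[r_ts_t|r_t's_t'] .
\]
In this sum exchange $r$ with $r'$, leaving $s$ and $s'$ in place. The matrix $U_S$ is
symmetric, and each factor $A$ changes sign by Lemma \ref{le:basic}(1). Hence
$E_S=(-1)^{|S|}E_S$, and the terms with $|S|=1$ or $|S|=3$ vanish. Also
$E_\emptyset=\norm{u}^2\norm{v}^2$.

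For $S=\{t,t'\}$, let $A_t$ be the matrix with entries
$A_t[r_tr_t'|s_ts_t']=A[r_ts_t|r_t's_t']$. It is either $\wh A$ or $\wh A^{\,T}$, and
\[
 E_S=\tr\bigl(\wh U_S^{\,T}A_t\,\wh V_S\,A_{t'}^T\bigr).
\]
So \eqref{eq:E} follows from \eqref{eq:holder}. The partial traces of $U_S$ are $U_t$ and
$U_{t'}$, and similarly for $V_S$, so \eqref{eq:marg} follows from Lemma \ref{le:realign}.
\end{proof}

\section{A Superlinear Lower Bound}

In this section we construct a matched pair for which $H(u,v)$ is large when $\lambda$ is
large. Let $F$ be the matrix obtained from $G$ by replacing each eigenvalue $t$ by
$\min\{t,\lambda\}$ and keeping the eigenvectors. It commutes with $G$, and
\begin{equation}\label{eq:F}
 0\preceq F\preceq G,\qquad F\preceq\lambda I,\qquad F^2\preceq\lambda G .
\end{equation}
We use the matched pair
\begin{equation}\label{eq:pair}
 u[i\,d\,c\,;l]=F[ic|ld],\qquad v[a\,k\,m\,;e]=F[ka|me],
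\end{equation}
for which
\[
 H[l,e]=\sum F[ic|ld]\,F[ka|me]\;L_{ia}\otimes L_{kd}\otimes L_{mc}.
\]
Since $F$ is symmetric, the marginals $U_1,V_2,V_3$ all equal $\tr_2(F^2)$, and the
marginals $V_1,U_2,U_3$ all equal $\tr_1(F^2)$. By \eqref{eq:F} and Lemma
\ref{le:basic}(2),
\begin{equation}\label{eq:Fmarg}
 \tr_2(F^2)\preceq\lambda qI,\qquad \tr_1(F^2)\preceq\lambda pI,\qquad
 \norm{u}^2=\norm{v}^2=\tr(F^2)\le\lambda D .
\end{equation}

\begin{prop}\label{pr:large}
If $\lambda\ge32$, then the pair \eqref{eq:pair} satisfies
$\norm{H(u,v)}\ge\frac{45}{128}\lambda^4$.
\end{prop}

\begin{proof}
We test $H$ against the array
\[
 C[l,e]=\sum_{j,b}L_{jb}\otimes L_{lb}\otimes L_{je}.
\]
Summing first over $l$ and $e$ with Lemma \ref{le:basic}(2), we find
\begin{equation}\label{eq:C}
 \norm{C}^2=\sum G[jb|j'b']\,G[lb|lb']\,G[je|j'e]=pq\,\tr G=D^2 .
\end{equation}
The inner product of the two arrays is
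\begin{equation}\label{eq:HC}
 \inner{H,C}=\sum F[ic|ld]\,F[ka|me]\;G[ia|jb]\,G[kd|lb]\,G[mc|je].
\end{equation}

We next write \eqref{eq:HC} as a trace. The matrix $FG^\Gamma=F(2I-G)$ is symmetric, and
hence so is $W=(FG^\Gamma)^\Gamma$. Its entries are
\begin{align*}
 W[ib|kc]&=(FG^\Gamma)[ic|kb]=\sum_{l,d}F[ic|ld]\,G[kd|lb],\\
 W[kc|ja]&=(FG^\Gamma)[ka|jc]=\sum_{m,e}F[ka|me]\,G[mc|je].
\end{align*}
Also $G[ia|jb]=G^\Gamma[ja|ib]$. Therefore
\begin{equation}\label{eq:trace}
 \inner{H,C}=\tr(G^\Gamma W^2)=2\tr(W^2)-\tr(GW^2).
\end{equation}

Put
\[
 \tau=\tr(GW)=\tr(G^\Gamma FG^\Gamma)=\tr\bigl(F(2I-G)^2\bigr).
\]
The Cauchy--Schwarz inequality for $G^{1/2}$ and $G^{1/2}W$ gives $\tr(GW^2)\ge\tau^2/D$.
Since $\Gamma$ only permutes entries, we also have
$\tr(W^2)=\tr(F^2(2I-G)^2)\le\lambda\tau$. So \eqref{eq:trace} yields
\begin{equation}\label{eq:tau}
 -\inner{H,C}\ \ge\ \tau\Bigl(\frac\tau D-2\lambda\Bigr).
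\end{equation}

It remains to bound $\tau$ from below. For $t\ge0$ we have $(t-2)^2\ge t(t-4)$ and
$t\min\{t,\lambda\}\ge\lambda t-\lambda^2/4$. Hence
\[
 \min\{t,\lambda\}\,(t-2)^2\ \ge\ t\Bigl(\lambda t-\frac{\lambda^2}4-4\lambda\Bigr).
\]
Sum this over the eigenvalues of $G$, using $\tr G=D$ and $\tr(G^2)=\lambda D$. For
$\lambda\ge32$ we get
\[
 \frac\tau D\ \ge\ \frac34\lambda^2-4\lambda\ \ge\ \frac58\lambda^2,\qquad
 \frac\tau D-2\lambda\ \ge\ \frac9{16}\lambda^2 .
\]
By \eqref{eq:tau}, $|\inner{H,C}|\ge\frac{45}{128}D\lambda^4$. The proposition now follows
from \eqref{eq:C} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{theo}\label{th:main}
For all $p,q\ge1$ we have $\ p*q\ge\frac12(pq)^{3/5}$.
\end{theo}

\begin{proof}
Let $\LL$ be normed of size $(p,q,N)$. If $D\le2^{10}$, then
$N\ge\max\{p,q\}\ge D^{1/2}\ge\frac12D^{3/5}$. So let $D>2^{10}$. By Lemma
\ref{le:basic}(3) it is enough to prove $\lambda\le2D^{2/5}$. As $2D^{2/5}>32$, we may
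assume that $\lambda\ge32$.

Apply Theorem \ref{th:cancel} to the pair \eqref{eq:pair}. By \eqref{eq:Fmarg} we have
$\norm{U_t}_\infty\norm{V_t}_\infty\le\lambda^2D$ for $t=1,2,3$. Hence \eqref{eq:marg}
gives $\norm{\wh U_S}_\infty\norm{\wh V_S}_\infty\le\lambda^2D$ for every two-element set
$S$. Take $\alpha=\beta=\infty$ and $\gamma=2$ in \eqref{eq:E}. Since
$\norm{\wh A}_2^2=D(\lambda-1)$, we obtain
\[
 \norm{H}^2\le\lambda^2D^2+3\lambda^2D^2(\lambda-1)\le3\lambda^3D^2 .
\]
Together with Proposition \ref{pr:large}, this shows that
\[
 \lambda^5\le3\Bigl(\frac{128}{45}\Bigr)^2D^2<32D^2 .
\]
Thus $\lambda<2D^{2/5}$, as required.
\end{proof}

Since $n\#n\le2n-1$, we have the following consequence.

\begin{coro}
For every $n\ge1024$ we have $n*n>n\#n$. Moreover, $(n*n)/(n\#n)\ge\frac14n^{1/5}$ for all
$n$.
\end{coro}

\section{Minimal Number of Squares in the Case $p=q$}

In this section $p=q=n$, so all indices have the same range. We write $X\lesssim Y$ if
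$X\le KY$ for an absolute constant $K$. We improve the estimates for the terms $E_S$ by
means of the quantities
\[
 \mu=\max\bigl\{\norm{\tr_1(G^2)}_\infty,\ \norm{\tr_2(G^2)}_\infty\bigr\},\qquad
 \kappa=\norm{\wh G}_4^4 .
\]
Note that $\lambda n^2=\tr(G^2)\le n\mu$, so $\mu\ge1$. For a matrix $M$ on
$\R^n\otimes\R^n$ define
\[
 R_M[ij|kl]=\sum_{a,b}M[ia|kb]\,M[ja|lb],\qquad
 R'_M[ab|cd]=\sum_{i,j}M[ia|jc]\,M[ib|jd].
\]
Exchanging the two arguments of $\LL$ exchanges $R_G$ with $R'_G$, and it leaves $\mu$ and
$\kappa$ unchanged. We write $R=R_G$.

\begin{lem}\label{le:R}
\begin{itemize}
\item[\rm(1)] $0\preceq R_F\preceq R_G$ and $0\preceq R'_F\preceq R'_G$.
\item[\rm(2)] $\tr R=n^3$, $\tr(R^2)=\kappa$ and $R^\Gamma=2nI-R$.
\item[\rm(3)] $\kappa=n^4+\norm{\wh A}_4^4$.
\item[\rm(4)] $\norm{G^\Gamma}_4^4\le\kappa$ and $\norm{G}_4^4\le81\kappa$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $\R^n$, and let $J$ send
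$\epsilon_i\otimes\epsilon_j$ to
$\sum_a(\epsilon_i\otimes\epsilon_a)\otimes(\epsilon_j\otimes\epsilon_a)$. Then
$R_M=J^T(M\otimes M)J$. By \eqref{eq:F} we have $0\preceq F\otimes F\preceq G\otimes G$.
The argument for $R'$ is the same.

(2) The value of $\tr R$ follows from $\tr_1G=nI$. The matrix $R$ is symmetric and has the
same entries as $\wh G\wh G^{\,T}$, so $\tr(R^2)=\kappa$. By Theorem \ref{th:equiv},
$G[la|jb]=2\delta_{jl}\delta_{ab}-G[ja|lb]$. Hence
\[
 R^\Gamma[ij|kl]=\sum_{a,b}G[ia|kb]\,G[la|jb]=2n\,\delta_{ik}\delta_{jl}-R[ij|kl].
\]

(3) Let $\iota$ be the identity matrix, viewed as a vector of length $\sqrt n$ in
$\R^n\otimes\R^n$. Then $\wh G=\wh A+\iota\iota^T$. The partial traces of $A$ vanish, so
$\wh A\iota=\wh A^{\,T}\iota=0$. Thus the nonzero singular values of $\wh G$ are those of
$\wh A$ together with $n$.

(4) For $1\le z\le N$ let $T_z$ be the matrix $(L_{ia}(z))_{i,a}$. As maps on $n\times n$
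matrices, $\wh G(Z)=\sum_zT_zZT_z^T$ and $G^\Gamma(Z)=\sum_zT_zZ^TT_z$. The map
$Z\mapsto PZQ$ has trace $\tr P\,\tr Q$. Computing the traces of $(\wh G\wh G^{\,T})^2$,
$(\wh G^{\,T}\wh G)^2$ and $(G^\Gamma)^4$ therefore gives
\begin{align*}
 \kappa&=\sum\bigl(\tr(T_{z_1}T_{z_2}^TT_{z_3}T_{z_4}^T)\bigr)^2
        =\sum\bigl(\tr(T_{z_4}^TT_{z_3}T_{z_2}^TT_{z_1})\bigr)^2,\\
 \norm{G^\Gamma}_4^4&=\sum\tr(T_{z_1}T_{z_2}^TT_{z_3}T_{z_4}^T)\,
                         \tr(T_{z_4}^TT_{z_3}T_{z_2}^TT_{z_1}).
\end{align*}
So $\norm{G^\Gamma}_4^4\le\kappa$ by the Cauchy--Schwarz inequality. By (3),
$\norm{G}_4\le2\norm{I}_4+\norm{G^\Gamma}_4\le2\sqrt n+\kappa^{1/4}\le3\kappa^{1/4}$.
\end{proof}

We now apply Theorem \ref{th:cancel} to a second matched pair.

\begin{prop}\label{pr:kappa}
We have $\kappa\lesssim n^4\mu^{1/3}$. Moreover, $\tr(R_G^3)\lesssim n^5\mu^{2/3}$ and
$\tr(R_G'^{\,3})\lesssim n^5\mu^{2/3}$.
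\end{prop}

\begin{proof}
Take
\[
 u[k\,i\,b\,;a]=G[ia|kb],\qquad v[c\,f\,l\,;(d,z)]=\sum_hG[hc|ld]\,L_{hf}(z),
\]
where $1\le z\le N$, and let $H=H(u,v)$. Its three tensor factors are $L_{kc}$, $L_{if}$
and $L_{lb}$. We test $H$ against
\[
 C[a,(d,z)]=\sum_{j,m,e}L_{je}(z)\;L_{md}\otimes L_{me}\otimes L_{ja}.
\]
Summing over $d$ and $a$, and then over $j$ and $m$, we get
\[
 \norm{C}^2=\sum G[je|j'e']\,G[md|m'd]\,G[me|m'e']\,G[ja|j'a]=n^5 .
\]
Grouping the six factors of the inner product in consecutive pairs gives
\begin{align*}
 \inner{H,C}&=\sum G[ia|kb]\,G[ja|lb]\;\,G[kc|md]\,G[hc|ld]\;\,G[me|if]\,G[je|hf]\\
 &=\sum R[ij|kl]\;R[kh|ml]\;R[mj|ih]\\
 &=\tr\bigl(R(R^\Gamma)^2\bigr)=\tr\bigl(R(2nI-R)^2\bigr).
\end{align*}

Next we bound $\norm{H}$. Up to the order of the indices, the two-index marginals of $u$
are
\[
 U_{12}=\wh G\wh G^{\,T},\qquad U_{13}=G^2,\qquad U_{23}=(G^\Gamma)^2 .
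\]
By Lemma \ref{le:R}(4), each has Frobenius norm at most $9\kappa^{1/2}$. Since
$\sum_fG[hf|h'f]=n\delta_{hh'}$, we have $V_1=n\tr_1(G^2)$ and $V_3=n\tr_2(G^2)$. The
remaining one-index marginal is
\[
 V_2[f|f']=\sum_{h,h'}(\tr_2(G^2))[h|h']\;G[hf|h'f']=\tr(G^2)\,\delta_{ff'},
\]
because $\tr_2(G^2)$ is symmetric and $A[hf|h'f']$ is antisymmetric in $h,h'$. So
$\norm{V_t}_\infty\le n\mu$ for each $t$, and \eqref{eq:marg} gives
$\norm{\wh V_S}_\infty\le n\mu$. Using \eqref{eq:E} with
$(\alpha,\beta,\gamma)=(2,\infty,4)$ and Lemma \ref{le:R}(3), we find
$|E_S|\le9n\mu\kappa$. Also $\norm{u}^2=\lambda n^2\le n^3$ and
$\norm{v}^2=n\tr(G^2)\le n^2\mu$, so $\norm{u}^2\norm{v}^2\le n\mu\kappa$. Theorem
\ref{th:cancel} now gives $\norm{H}^2\le28n\mu\kappa$. Consequently
\[
 \tr\bigl(R(2nI-R)^2\bigr)\le\norm{H}\,\norm{C}\lesssim n^3(\mu\kappa)^{1/2}.
\]

For $t\ge0$ we have $t^3\le4t(2n-t)^2+16n^2t$, as one sees by treating $t\ge4n$ and
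$t\le4n$ separately. Sum this over the eigenvalues of $R$. Since $\tr R=n^3$ and
$\mu\kappa\ge n^4$, we obtain
\begin{equation}\label{eq:R3}
 \tr(R^3)\lesssim n^3(\mu\kappa)^{1/2}.
\end{equation}
On the other hand, $R\succeq0$ implies
$\kappa^2=(\tr(R^2))^2\le\tr R\,\tr(R^3)=n^3\tr(R^3)$. Hence
$\kappa^{3/2}\lesssim n^6\mu^{1/2}$, which is the first claim. Substituting it into
\eqref{eq:R3} gives the bound for $R_G$. The bound for $R'_G$ follows by exchanging the
arguments of $\LL$.
\end{proof}

\begin{prop}\label{pr:lambda}
Every normed bilinear form of size $(n,n,N)$ satisfies
\[
 \lambda\lesssim\max\bigl\{n^{2/3}\mu^{1/15},\ n^{8/11}\mu^{1/33}\bigr\}.
\]
\end{prop}

\begin{proof}
We may assume that $\lambda\ge32$. Return to the pair \eqref{eq:pair}. By \eqref{eq:marg}
and \eqref{eq:Fmarg}, all the matrices $\wh U_S$ and $\wh V_S$ with $|S|=2$ have operator
norm at most $\lambda n$. By Lemma \ref{le:R}(3) and Proposition \ref{pr:kappa},
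$\norm{\wh A}_4^2\lesssim n^2\mu^{1/6}$.

The marginals $V_{12}$ and $U_{13}$ both equal $F^2$, up to the order of the indices, and
$\norm{F^2}_2\le\lambda\norm{F}_2\le\lambda^{3/2}n$. So \eqref{eq:E}, with
$\{\alpha,\beta\}=\{2,\infty\}$ and $\gamma=4$, gives
\[
 |E_{12}|+|E_{13}|\lesssim\lambda^{3/2}n\cdot\lambda n\cdot n^2\mu^{1/6}
 =\lambda^{5/2}n^4\mu^{1/6}.
\]
The right side also bounds $\norm{u}^2\norm{v}^2$, which is at most $\lambda^2n^4$.

For the last term, the definitions give $\wh U_{23}=R'_F$ and $\wh V_{23}=R_F$. By Lemma
\ref{le:R}(1) and Proposition \ref{pr:kappa},
\[
 \norm{R_F}_4^4\le\norm{R_F}_\infty\tr(R_F^3)\le\lambda n\,\tr(R_G^3)
 \lesssim\lambda n^6\mu^{2/3},
\]
and the same holds for $R'_F$. So \eqref{eq:E} with $\alpha=\beta=\gamma=4$ gives
\[
 |E_{23}|\lesssim\lambda^{1/2}n^3\mu^{1/3}\cdot n^2\mu^{1/6}=\lambda^{1/2}n^5\mu^{1/2}.
\]
Combining these estimates with Theorem \ref{th:cancel} and Proposition \ref{pr:large}, we
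arrive at
\[
 \lambda^8\lesssim\lambda^{1/2}n^5\mu^{1/2}+\lambda^{5/2}n^4\mu^{1/6}.
\]
One of the two terms on the right is at least half of their sum, and the proposition
follows.
\end{proof}

The eigenvalues of each partial trace of $G^2$ have mean $\lambda n$, but the largest of
them may be much greater. We remove the large ones by restricting $\LL$ to subspaces.

\begin{theo}\label{th:square}
There is an absolute constant $c>0$ such that $n*n\ge c\,n^{17/14}$ for all $n\ge1$.
\end{theo}

\begin{proof}
We first describe one restriction step. Let $\LL$ be normed of size $(\nu,\nu,N)$, with
Gram matrix $G$ and parameter $\lambda$, and let $0<\theta<1$. Each partial trace of $G^2$
is positive semidefinite with trace $\lambda\nu^2$, so fewer than $\theta\nu$ of its
eigenvalues exceed $\lambda\nu/\theta$. Put $\nu'=\lceil(1-\theta)\nu\rceil$. Choose
subspaces $X,Y\subseteq\R^\nu$ of dimension $\nu'$, spanned by eigenvectors of
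$\tr_2(G^2)$ and $\tr_1(G^2)$ respectively, with eigenvalues at most $\lambda\nu/\theta$.
The restriction of $\LL$ to $X\times Y$ is normed of size $(\nu',\nu',N)$. In orthonormal
bases its Gram matrix is the compression $\Pi G\Pi$, where $\Pi$ is the orthogonal
projection onto $X\otimes Y$. Since $(\Pi G\Pi)^2\preceq\Pi G^2\Pi$, the parameter $\mu$
of the restricted form is at most $\lambda\nu/\theta$.

Now start with a normed form $\LL_w$ of size $(n,n,N)$, where the integer $w\ge1$ is
chosen so that $15^{-w}\log n\le1$. For $t=w,w-1,\dots,1$, obtain $\LL_{t-1}$ from $\LL_t$
by a restriction step with $\theta=2^{-t-1}$. Let $(n_t,n_t,N)$ be the size of $\LL_t$,
and let $\lambda_t$ and $\mu_t$ be its parameters. Then
\[
 n_0\ \ge\ n\prod_{t\ge1}(1-2^{-t-1})\ \ge\ \frac n2 .
\]
Put $\omega_t=\max\{1,\lambda_tn^{-11/14}\}$, so that
$\mu_{t-1}\le2^{t+1}\omega_t\,n^{25/14}$. We have
\[
 \frac23+\frac{25}{14\cdot15}=\frac{11}{14},\qquad
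 \frac8{11}+\frac{25}{14\cdot33}=\frac{361}{462}<\frac{11}{14}.
\]
Proposition \ref{pr:lambda}, applied to $\LL_{t-1}$, therefore gives
\[
 \omega_{t-1}\le K\bigl(2^{t+1}\omega_t\bigr)^{1/15}
\]
with an absolute constant $K\ge1$. By Lemma \ref{le:basic}(3), $\omega_w\le n$. Iterating,
we get
\[
 \log\omega_0\le\sum_{t\ge1}15^{1-t}\Bigl(\log K+\frac{(t+1)\log2}{15}\Bigr)
 +15^{-w}\log n\lesssim1 .
\]
Thus $\lambda_0\lesssim n^{11/14}$. Lemma \ref{le:basic}(3), applied to $\LL_0$, yields
$N\ge n_0^2/\lambda_0\ge c\,n^{17/14}$.
\end{proof}

A formula with integer coefficients is in particular a real one. So we obtain the
following improvement of \cite{HWY13}.

\begin{coro}
Every sums of squares formula of size $(n,n,N)$ with integer coefficients has
$N\ge c\,n^{17/14}$.
\end{coro}

\begin{rem}
The identity $G+G^\Gamma=2I$ and the bound $\operatorname{rank}G\le N$ also hold for
formulas with complex coefficients. Our proofs use in addition that $G\succeq0$, which is
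special to the real case. Hence they do not yield the circuit lower bound considered in
\cite{HWY11}. We have no reason to think that the exponent $17/14$ is optimal.
\end{rem}

\end{document}
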